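\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\F{{\mathbb F}}
\def\Qb{{\overline\Q}}\def\fH{{\mathfrak H}}
\def\cE{{\mathcal E}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cR{{\mathcal R}}\def\cS{{\mathcal S}}\def\cT{{\mathcal T}}\def\cU{{\mathcal U}}
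\def\e{{\mathbf e}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Heegner Points, Siegel Units and the Finiteness of the Tate--Shafarevich Group for $K_2$ of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication. We prove the conjecture of Bloch and Kato that the Tate--Shafarevich group of the motive $H^1(E)(2)$, whose order enters their formula for $L(E,2)$, is finite. Thus its $p$-part vanishes for almost all $p$. We also show that the $p$-adic Selmer group of this motive has the predicted rank for every $p$. The same holds for all non-CM newforms of weight two. The proof uses symbols that pair a Heegner point with a value of a Siegel unit. We show that they generate a finitely generated group, that they are the Fourier coefficients of a Siegel modular form of Saito--Kurokawa type, and that the resulting Maass relations bound the dual Selmer group for all $p$ at once.
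\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to prove the finiteness of the Tate--Shafarevich group that Bloch and Kato \cite{BK} attach to $K_2$ of an elliptic curve $E/\Q$. In their conjectural formula for $L(E,2)$, its order takes the place that the class number has in Dirichlet's formula.

Our starting point is the paper \cite{BPPS} of Busuioc, Park, Patashnick and Stevens. There the Steinberg symbols of Siegel units, whose regulators compute $L(E,2)$ by Beilinson's theorem \cite{Bei}, are assembled into a modular symbol. The relations come from the reciprocity law on a curve, and the authors express the hope that such structures will bear on Euler systems and on special values. We use the same two ingredients, Siegel units and reciprocity, but we replace one of the two units by a Heegner point. The resulting symbols are indexed by binary quadratic forms, and they have two properties:

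(H-1) after the level is inverted, they generate a finitely generated module;

(H-2) up to torsion, they satisfy the Maass relations.

\noindent Together these say that an infinite family of relations holds with a single denominator. That is what allows us to treat all primes $p$ simultaneously.

We recall the group in question. For an abelian variety $A/\Q$ and a prime $p$, put
\[
T=T_pA,\qquad T^*=\Hom(T,\Z_p)=H^1(A_\Qb,\Z_p),\qquad V^*=T^*\otimes\Q_p,\qquad W_p=V^*/T^*.
\]
The Bloch--Kato Selmer group $H^1_f(\Q,W_p)$ consists of the classes which at every place $v$ lie in the image of $H^1_f(\Q_v,V^*)$. The module $W_p$ is the Cartier dual of $T(1)=H^1(A^\vee_\Qb,\Z_p(2))$, whose first Galois cohomology receives the $p$-adic regulator on $K_2(A^\vee)$. For any such $p$-adic realization, the $p$-part of the Tate--Shafarevich group is the quotient of the Selmer group by its maximal divisible subgroup.

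Earlier work treats one prime at a time, under a hypothesis at that prime. For curves with complex multiplication, Bloch and Kato \cite[\S7]{BK} obtained the $p$-part of their formula for regular $p$, and Kings \cite{Kin} obtained it assuming the finiteness of an $H^2$. For modular forms, Kato \cite{Kat} bounds the Selmer group provided that the $p$-adic realization of his zeta element is nonzero. Gealy \cite{Gea} deduces a weak form of the conjecture at negative twists from Kato's main conjecture and a finiteness hypothesis of Leopoldt type. The vanishing of the relevant $H^2$, apart from local terms, is predicted by conjectures of Bloch \cite{Blo} and Jannsen \cite{Jan}. We know of no elliptic curve for which the finiteness of the whole Tate--Shafarevich group of $H^1(E)(2)$ appears in the literature.

Several of our ideas have precedents. That symbols of special elements, governed by an automorphic object, should control an $H^2$ is the theme of Sharifi's conjectures \cite{Sha}. Our symbols and relations are of the kind studied by Bloch \cite{Blo} and Somekawa \cite{Som}. The modularity of special zero-cycles goes back to Gross--Kohnen--Zagier \cite{GKZ}, Kudla--Millson \cite{KM}, W.~Zhang \cite{Zha} and Bruinier--Westerholt-Raum \cite{BR}. Our proof of (H-1) is an integral version of the argument of Aoki \cite{Aok} and \cite{BR}, which plays a bound on the order of vanishing against the symmetry of Fourier coefficients. The Hecke identities behind (H-2) are those of Yoshida's lift \cite{Yos}, and the derived classes of Section \ref{selmer} are Kolyvagin's \cite{Kol}.

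\subsection{Statement of theorems and the Maass relations}\label{statements}

\begin{theorem}\label{main}
Let $A/\Q$ be an abelian variety attached to a newform of weight two, of any level and character, without complex multiplication. Then the group
\[
\bigoplus_p H^1_f(\Q,W_p)
\]
is finite.
\end{theorem}

By modularity this covers every elliptic curve over $\Q$ without complex multiplication. There is no hypothesis on the rank, on the reduction or on the residual representations, and $p=2$ is included.

\begin{corollary}\label{cor}
Let $A$ be as in Theorem \ref{main}.
\begin{enumerate}[(1)]
\item The Bloch--Kato Tate--Shafarevich group $\Sha(H^1(A)(2))$ is finite.
\item For every $p$, the space $H^1_f(\Q,H^1(A_\Qb,\Q_p(2)))$ has dimension $\dim A=\ord_{s=0}L(A,s)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the theorem to $A^\vee$. By Flach's duality \cite{Fla}, the $p$-part of the group in (1) is dual to a quotient of the corresponding $H^1_f(\Q,W_p)$. In (2) the dual Selmer space vanishes. By the Poitou--Tate formula the dimension is therefore that of the tangent space, $2\dim A$, minus that of the invariants of complex conjugation, $\dim A$.
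\end{proof}

We now define the symbols. Let $N$ be a multiple of $6$. Let $Y=Y(N)$ be the curve over $\Q$ that classifies pairs $(E,\alpha)$ with $\alpha:(\Z/N)^2\simeq E[N]$, and let $X$ be its compactification. Let $g\in\cO(Y)^\times$ be the Siegel unit
\[
g(E,\alpha)={}_{N+1}\theta_E(\alpha(1,0)),
\]
where ${}_{N+1}\theta_E$ is Kato's theta function \cite[Proposition 1.3]{Kat}. Since $N$ is not a prime power, $g$ and $g^{-1}$ are integral over $\Z[j]$ \cite[Chapter 2, Theorem 2.2]{KL}.

For two points $y=(E,\alpha)$ and $y'=(E',\alpha')$, the Weil pairing of the basis $\alpha'$ is the $\nu$-th power of that of $\alpha$ for a unique $\nu=\nu(y,y')\in(\Z/N)^\times$. A homomorphism $\varphi:E\to E'$ has a matrix $\mu(\varphi)=\alpha'^{-1}\varphi\alpha\in M_2(\Z/N)$, and $\deg\varphi\equiv\nu\det\mu(\varphi)$. For $m\ge1$, the \emph{isogeny curve} $C(m,\nu,\mu)$ classifies triples $(y,y',\varphi)$ with these invariants and with $\deg\varphi=m$. Both of its projections to $Y$ are finite \'etale.

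\begin{definition}
Let $Y^{\rm cm}\subset Y(\Qb)$ be the set of CM points, and put
\[
\cU=\bigl(\Z[Y^{\rm cm}]\otimes\overline\Z^\times\bigr)^{G_\Q}.
\]
This is the direct sum of the unit groups of the residue fields of the closed CM points. A Galois invariant cycle $Z=\sum n_i(y_i,y_i')$ of pairs of CM points has a \emph{symbol}
\[
[Z]=\sum n_i\;y_i\otimes g(y_i')\in\cU.
\]
Let $\cR\subset\cU$ be generated by the $[\dv f]$, where $f$ runs over the rational functions on isogeny curves whose divisors are supported at CM points.
\end{definition}

\begin{definition}
Let $\Lambda$ be a lattice of rank two with a positive definite quadratic form $Q$. Let $\nu\in(\Z/N)^\times$, and let $\mu:\Lambda\to M_2(\Z/N)$ be linear. The cycle $Z(\Lambda,Q,\nu,\mu)$ is the sum of the pairs $(y,y')$ over all triples $(y,y',\varphi)$ in which $\nu(y,y')=\nu$ and $\varphi:\Lambda\to\Hom(E,E')$ is a linear map with $\deg\circ\,\varphi=Q$ and with matrix $\mu$. We put
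\[
\xi(\Lambda,Q,\nu,\mu)=[Z(\Lambda,Q,\nu,\mu)],
\]
and we let $\cM\subset\cU$ be the subgroup generated by these symbols.
\end{definition}

The data $Q$ and $\mu$ make sense on any lattice in $\Lambda\otimes\Q$ that agrees with $\Lambda$ at the primes dividing $N$. The cycle is zero if $Q$ is not integral on the lattice.

\begin{theorem}\label{fg}
The image of $\cM$ in $(\cU/\cR)\otimes\Z[1/N]$ spans a finitely generated $\Z[1/N]$-module.
\end{theorem}

\begin{theorem}[The Maass relations]\label{maass}
Let $\ell\equiv-1\pmod N$ be prime and let $t\in\SO(Q)(\Q_\ell)$. Let $t\Lambda$ be the lattice that equals $t(\Lambda\otimes\Z_\ell)$ at $\ell$ and $\Lambda$ elsewhere. Then
\[
\xi(t\Lambda,Q,\nu,\mu)-\xi(\Lambda,Q,\nu,\mu)
\]
has finite order in $\cU/\cR$.
\end{theorem}

We do not determine the order of $\Sha$, and we say nothing about the finite generation of $K_2(A)$. Forms with complex multiplication are excluded because we need many primes $\ell\equiv-1\pmod{Np^n}$ at which the Hecke operator is an isogeny of $A$.

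In Section \ref{background} we attach a lifting problem in Galois cohomology to each element of $\cU$, and we recall what we need about Galois images. Section \ref{symbols} proves Theorems \ref{fg} and \ref{maass}, and Section \ref{selmer} deduces Theorem \ref{main}. The appendix shows that the lifting problem is solvable for the elements of $\cR$.

\subsection{Remark on Kato's method}

Kato's Euler system bounds the Selmer group in terms of the divisibility of one class $z_p\in H^1(\Q,T(1))$, the realization of a Beilinson--Kato element. At a critical point, the explicit reciprocity law ties such a class to an algebraic number, and this controls its divisibility for almost all $p$. At $s=2$ the class $z_p$ is tied only to a value of the $p$-adic $L$-function outside the range of interpolation. That value is not known to be nonzero, let alone a unit. The nonvanishing of the real regulator does not help, because $K_2(A)$ is not known to be finitely generated.

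Our argument does not use $z_p$. The only nonvanishing that it needs is that of a Heegner point and of an elliptic unit over one fixed number field. These lie in finitely generated groups, so they are divisible by only finitely many primes.

\section{Background and notation}\label{background}

We write $\iota$ for complex conjugation and $\e(x)=e^{2\pi ix}$. Each $H^1_f(\Q,W_p)$ has finite $p$-torsion, so Theorem \ref{main} says that one positive integer kills all of these groups. This statement is invariant under isogeny. We may therefore assume that $A$ is the quotient of the Jacobian of $X_1(N_0)$ cut out by the newform, where $N_0$ is its level, and we take $N$ divisible by $N_0$.

Map $X$ to $A$ through $X_1(N_0)$, using a rational cusp as base point. After multiplying by an integer we obtain, by the Manin--Drinfeld theorem, a morphism
\[
\pi:X\longrightarrow A
\]
over $\Q$ which has finite fibres and sends all cusps to $0$. For $\ell\nmid N$ let $T_\ell(E,\alpha)$ be the sum of the $\ell+1$ quotients of $E$ by subgroups of order $\ell$, each with the image of $\alpha$. Suppose that $\ell\equiv-1\pmod N$. Then
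\begin{equation}\label{hecke}
\sum_{y'\in T_\ell y}\pi(y')=a_\ell\,\pi(y),\qquad \prod_{y'\in T_\ell y}g(y')=g(y)^{\ell+1},
\end{equation}
where $a_\ell\in\End(A)$ acts on $T$ as $\mathrm{Fr}_\ell+\ell\,\mathrm{Fr}_\ell^{-1}$ if $\ell\ne p$. The second identity holds because Kato's function $\theta$ is even and is compatible with norms under isogenies of degree prime to $N+1$: the product equals $\theta_E(x)^\ell\theta_E(\ell x)$, where $x=\alpha(1,0)$.

\subsection{Local conditions}\label{localcond}

Let $v$ be a prime and $G_v$ a decomposition group. Let $\chi_v\in H^1(\Q_v,\Z_p)$ be the unramified character that sends Frobenius to $1$. Over a suitable finite extension $k$ of $\Q_v$ we have Raynaud's uniformization $A^{\rm an}=\mathbb G^{\rm an}/\Pi$, where $\Pi$ is a lattice and $\mathbb G$ is an extension of an abelian variety with good reduction by a split torus \cite{BL}. It gives an exact sequence
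\begin{equation}\label{raynaud}
0\to T_p\mathbb G\to T\to\Pi\otimes\Z_p\to0 .
\end{equation}
By weights (of the crystalline Frobenius if $v=p$), no nonzero functional on $T_p\mathbb G$ is fixed by an open subgroup of $G_v$. In particular $(V^*)^{G_k}=\Hom(\Pi,\Q_p)$, and this is zero if $v\nmid N$.

\begin{lemma}\label{local}
\begin{enumerate}[(1)]
\item $H^1_f(\Q_v,V^*)=\chi_v\cup(V^*)^{G_v}$.
\item Let $\eta\in(T^*)^{G_v}$, let $L/\Q_v$ be finite and let $P\in A(L)$. Then $\eta$ maps the Kummer class of $P$ to zero in $H^1(L,\Z_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The right side is contained in the left side. The left side has dimension $\dim(V^*)^{G_v}$, also for $v=p$, because $\mathrm{Fil}^0H^1_{\rm dR}=H^1_{\rm dR}$. The cup product with $\chi_v$ is injective on the invariants of the representation $\Hom(\Pi,\Q_p)$, which has finite image. By the remark after \eqref{raynaud}, the $H^1$ of this representation injects into $H^1(\Q_v,V^*)$.

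(2) We may enlarge $L$, since $H^1(L,\Z_p)$ is torsion free. Then $P$ lifts to $\mathbb G(L)$, so its Kummer class comes from $T_p\mathbb G$, on which $\eta$ vanishes.
\end{proof}

\subsection{Admissible lifts}

A \emph{marked set} is a $G_\Q$-set $\Sigma$ with finite orbits, together with an equivariant map $\Sigma\to A(\Qb)$. Put $U(\Sigma)=(\Z[\Sigma]\otimes\overline\Z^\times)^{G_\Q}$. If $\Sigma$ is finite, the Tate module $\cE_\Sigma$ of the $1$-motive $[\Z[\Sigma]\to A]$ is an extension
\[
0\to T\to\cE_\Sigma\to\Z_p[\Sigma]\to0,
\]
given by the Kummer classes of the marked points.

Let $M$ be a power of $p$, or let $M=0$, in which case the coefficients are $\Z_p$. By Shapiro's lemma, $H^1(\Q,\Z_p[\Sigma](1)/M)$ is the product of the groups $L^\times/L^{\times M}$ (the $p$-adic completions if $M=0$), where $L$ runs over the fields corresponding to the orbits. So it receives a map from $U(\Sigma)$. A \emph{lift} of an element is a preimage in $H^1(\Q,\cE_\Sigma(1)/M)$.

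\begin{definition}
A class $b\in H^1(\Q,\cE_\Sigma(1)/M)$ is \emph{admissible at $v$} if, for every $G_v$-invariant functional $\eta:\cE_\Sigma\to\Z_p$, the class $\eta(b)\in H^1(\Q_v,\Z_p(1)/M)$ has valuation zero in $\Z_p/M$. Equivalently, $b$ is orthogonal to all the classes $\chi_v\cup\eta$ under local duality. We call $b$ \emph{admissible} if this holds for every prime $v$.
\end{definition}

Every $\eta\in(T^*)^{G_v}$ extends to an invariant functional on $\cE_\Sigma$. Indeed the obstruction lies in a sum of groups $H^1(L,\Z_p)$, and it vanishes by Lemma \ref{local}(2).

\begin{lemma}\label{pullback}
Let $\Sigma,\Sigma'$ be finite marked sets, and let $h:\Z[\Sigma']\to\Z[\Sigma]$ be an equivariant homomorphism compatible with the maps to $A$. Let $S$ be a set of primes, and let $w\in H^1(\Q,\Z_p[\Sigma'](1)/M)$ have valuation zero at all primes above $S$. If $h(w)$ has a lift $b$ that is admissible at $S$, then so does $w$. If the modules and the classes $w,b$ are unramified outside a given finite set of primes, the lift of $w$ can be chosen so too.
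\end{lemma}

\begin{proof}
The exact sequence $0\to\cE_{\Sigma'}\to\cE_\Sigma\oplus\Z_p[\Sigma']\to\Z_p[\Sigma]\to0$ gives a class $b'$ that maps to $(b,w)$. Let $\eta'$ be a $G_v$-invariant functional on $\cE_{\Sigma'}$, and extend $\eta'|_T$ to an invariant functional $\eta$ on $\cE_\Sigma$. Then $\eta'$ is the sum of the pullback of $\eta$ and an invariant functional on $\Z_p[\Sigma']$. For $v\in S$ both give valuation zero.
\end{proof}

For any marked set let $U_p(\Sigma)\subset U(\Sigma)$ be the subgroup of elements that have an admissible lift with $\Z_p$-coefficients. By Lemma \ref{pullback}, this does not depend on the finite subset of $\Sigma$ used to support the element.

\begin{lemma}\label{bounded}
\begin{enumerate}[(1)]
\item If $\Sigma$ is finite, a $\Z_p$-lift of an element of $U(\Sigma)$ is unramified at every $v\nmid Np$ at which $\Sigma$ is unramified.
\item The torsion subgroup of $U(\Sigma)/U_p(\Sigma)$ is killed by a power of $p$.
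\end{enumerate}
\end{lemma}

\begin{proof}
(1) The residue of the lift at $v$ is a Frobenius invariant element of $\cE_\Sigma$ that maps to zero in $\Z_p[\Sigma]$. But $T$ has no nonzero Frobenius invariants.

(2) The obstruction to lifting $w$ is a class in $H^2(\Q,T(1))$. It is a sum of corestrictions of cup products of the Kummer classes of a point and of a unit. Above $v\nmid Np$ both factors are unramified, so the obstruction is locally trivial there. By the localization sequence it lies in the image of the finitely generated $\Z_p$-module $H^2(\Z[1/Np],T(1))$.

If it vanishes, choose a lift $b$. The valuation of $\eta(b)$ depends only on $\eta|_T$. So the obstruction to finding an admissible lift lies in the cokernel of
\[
H^1(\Q,T(1))\to\bigoplus_{v\mid N}\Hom\bigl((T^*)^{G_v},\Z_p\bigr).
\]
Both obstructions are additive. Hence $U(\Sigma)/U_p(\Sigma)$ is an extension of two subgroups of finitely generated $\Z_p$-modules.
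\end{proof}

We mark $Y^{\rm cm}$ by $\pi$, so that $\cU=U(Y^{\rm cm})$, and we put $\cU_p=U_p(Y^{\rm cm})$. The following form of the reciprocity law is proved in Section \ref{appendix}.

\begin{proposition}\label{reciprocity}
For every $p$ we have $\cR\subset\cU_p$.
\end{proposition}

We use global duality in the following form.

\begin{theorem}[{\cite[Theorem 1.3]{MS}}]\label{CT}
Let $0\to D_1\to D\to D_2\to0$ be an exact sequence of finite $G_\Q$-modules, and choose local conditions on $D$ that are the unramified ones almost everywhere. Give $D_1$ their preimages, $D_2$ their images, and the Cartier duals the orthogonal conditions. Then the conditions on $D_1^\vee$ are the images of those on $D^\vee$, and the cokernels of
\[
\Sel(D)\to\Sel(D_2)\qquad\text{and}\qquad\Sel(D^\vee)\to\Sel(D_1^\vee)
\]
are dual to each other.
\end{theorem}

\subsection{Galois images}

\begin{proposition}\label{images}
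Let $H$ be a number field.
\begin{enumerate}[(1)]
\item There is an integer $n_0\ge1$ such that, for every $p$, every $n_0$-th power in $\Z_p^\times$ is the action on $T$ of an element of $G_H$.
\item Let $J=A\times\mathbb G_m^r$, and let $P\in J(H)$ generate a Zariski dense subgroup of a connected algebraic subgroup $J_P$. Then the image of the Kummer homomorphism $\Gal(\Qb/H(J[n]))\to J_P[n]$ of $P$ has index bounded independently of $n$.
\item There is an integer $C\ge1$ with the following property. For every $p$ there is an element $\tau_0$ of the closed second derived subgroup of $G_H$ such that the cokernel of $\iota\tau_0-(\iota\tau_0)^{-1}$ on $T$ is killed by $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is a theorem of Serre \cite[Th\'eor\`eme 3]{Win}, and (2) is \cite[Theorem 1]{Ber}.

For (3), let $K_f$ be the coefficient field of the newform. Then $T\otimes\Q_p$ is free of rank two over $K_f\otimes\Q_p$, and $\iota\tau_0$ has determinant $-1$. So the operator is multiplication by $\tr(\iota\tau_0)$.

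As the newform has no complex multiplication, for each embedding $K_f\to\overline\Q_p$ the Zariski closure of the image of $G_H$ in $\GL_2$ contains $\SL_2$ \cite{Rib1}. The same is then true of the second derived subgroup. The identity component of its Zariski closure in the product over all embeddings is irreducible, and none of the traces vanishes identically on it. So for each $p$ we can make $\tr(\iota\tau_0)$ invertible in $K_f\otimes\Q_p$.

For almost all $p$, the image of $G_H$ contains $\SL_2(\Z_p)$ in a suitable basis of $T$ over $\cO_{K_f}\otimes\Z_p$ \cite[Theorem 3.1]{Rib2}, and this group is perfect. Modulo each prime above $p$, the function $\gamma\mapsto\tr(\iota\gamma)$ is a nonzero linear form, so it has $O(p^2)$ zeros in $\SL_2(\F_p)$. For large $p$ we can therefore make the trace a unit.
\end{proof}

\section{The generating series of symbols}\label{symbols}

In this section all symbols are taken in $\cU/\cR$. We write $[m,r,n]$ for the form $mx^2+rxy+ny^2$ on $\Z^2$.

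\subsection{Theta series on isogeny curves}

Give $M_2(\Q)$ the quadratic form $\det/N$, with bilinear form $(\ ,\ )$. The lattice $L=M_2(\Z)$ is then the dual of the even lattice $NL$. A \emph{test function} on $M_2(\Q)$ is a function that is supported on a lattice and periodic under a lattice. We normalize the Fourier transform so that $1_{\mu+NL}$ goes to $N^{-2}\sum_{\mu'\in L/NL}\e(-(\mu,\mu'))1_{\mu'+NL}$.

\begin{theorem}[Kudla--Millson \cite{KM}]\label{KM}
Let $\Gamma$ be a principal congruence subgroup of level at least $3$, and let $\phi$ be a test function invariant under $\Gamma\times\Gamma$. For $y\in M_2(\Q)$ with $\det y>0$, let $\langle y\rangle$ be the endomorphism of the first homology of the compactification of $\Gamma\backslash\fH$ that is induced by the graph of $y$. Then
\[
\theta_\phi=\sum_{y\bmod\Gamma\times\Gamma,\ \det y>0}\phi(y)\,\langle y\rangle\,q^{\det y/N}
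\]
is a cusp form of weight two. It satisfies $\theta_\phi(\tau+1)=\theta_{\e(\det/N)\phi}(\tau)$ and $\theta_\phi(-1/\tau)=\tau^2\theta_{\hat\phi}(\tau)$.
\end{theorem}

This is the component in $H^1\otimes H^1$ of their series for signature $(2,2)$. Its constant term is a multiple of the Hodge class and contributes nothing to this component.

Fix $m\ge1$, $\nu$ and $\mu_1\in M_2(\Z/N)$. Let $\rho_1$ be the Weil representation of $\SL_2(\Z/N)$ attached to the quadratic form $\nu\det/N$ on $M_2(\Z/N)$. Let $d$ be a power of $2$, and put $N'=Nd^2$ and $R=\Z[1/N,\e(1/N')]$. For $\mu\in M_2(\Z/N)$ and $a,b\in d^{-1}\Z$ define the formal series
\begin{equation}\label{fab}
f_{\mu,a,b}=\sum_{r^2<4mn}\xi\bigl(\Z^2,[m,r,n],\nu,(\mu_1,\mu)\bigr)\;\e\Bigl(\frac{br+mab}N\Bigr)\,q^{(n+ra+ma^2)/N}.
\end{equation}
Each power of $q$ occurs finitely often. Let $\cS$ be the $R$-module of families $h=(h_{\mu,a,b})$ of cusp forms of weight two, with Fourier coefficients in $R$, which depend only on $a,b$ modulo $Nd$ and satisfy
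\begin{equation}\label{law}
h_{\bullet,a,b}\,|_2\,\gamma=\rho_1(\gamma)\,h_{\bullet,(a,b)\gamma}\qquad(\gamma\in\SL_2(\Z)).
\end{equation}
These are vector valued forms for a representation of $\SL_2(\Z/N')$ by matrices over $R$.

\begin{proposition}\label{theta}
The family $(f_{\mu,a,b})$, with coefficients in $R\otimes\cU/\cR$, is a finite sum $\sum h_i\otimes w_i$ with $h_i\in\cS$ and $w_i\in\cU/\cR$.
\end{proposition}

\begin{proof}
Put $C=C(m,\nu,\mu_1)$, with universal isogeny $\varphi_1$. Let $\tilde C\to C$ be the finite \'etale cover on which $\alpha$ and $\alpha'$ are lifted to level $N'$. Its degree is invertible in $R$. Let $C_0$ be a connected component of $\tilde C$, and let $S$ be the component of $Y(N')\times Y(N')$ to which it maps. Thus $S$ is a product of two geometrically connected curves over $\Q(\mu_{N'})$ with rational cusps.

Let $\mathbb T\subset\Pic(S)$ be generated by the isogeny curves of level $N'$. Suppose that a combination of these curves induces the zero map between the two Jacobians. On the complete surface its line bundle is then an exterior tensor product. Restriction to the fibres over cusps shows that both factors come from cuspidal divisors. So the combination is zero in $\Pic(S)$. Hence $\mathbb T$ is free of finite rank, and Theorem \ref{KM} holds with coefficients in $\mathbb T\otimes\C$.

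Uniformize $S(\C)$ by $\fH\times\fH$, so that homomorphisms $E\to E'$ become elements of $L$. The level structures identify $L/NL$ with $M_2(\Z/N)$, and $\det$ with $\nu\det$. Let $x\in L$ represent $\varphi_1$ at some point of $C_0$, and define test functions by
\[
\phi_{\mu,a,b}(y+ax)=1_{\mu+NL}(y)\;\e\bigl(b(x,y)+mab/N\bigr).
\]
They depend only on $a,b$ modulo $Nd$. One checks directly that
\[
\e(\det/N)\,\phi_{\mu,a,b}=\e(\nu\det\mu/N)\,\phi_{\mu,a,a+b},\qquad
\hat\phi_{\mu,a,b}=N^{-2}\sum_{\mu'}\e(-(\mu,\mu'))\,\phi_{\mu',b,-a}.
\]
So the series $\theta_{\phi_{\mu,a,b}}$ satisfy \eqref{law}. The value $\phi_{\mu,a,b}(w)$ lies in $R$, vanishes unless $dw\in L$, and depends only on $dw$ and $x$ modulo $N'$. Therefore this family of series lies in $\cS\otimes\mathbb T$.

Pull it back to $\Pic(C_0)\otimes R$. The matrix of $\varphi_1$ modulo $N'$ is constant on $C_0$. So the terms of $\theta_{\phi_{\mu,a,b}}$ correspond to the quasi-isogenies $\varphi_2+a\varphi_1$, where $\varphi_2\in\Hom(E,E')$ has matrix $\mu$. If $\varphi_2\in\Q\varphi_1$, the term contributes the normal bundle of $C_0$ in $S$. This is the tangent bundle of $C_0$, whose sixth power is trivialized by $\Delta$, so it vanishes in $\Pic(C_0)\otimes R$. Otherwise $\varphi_1,\varphi_2$ span a lattice with a positive definite form $[m,r,n]$, and their graphs meet transversally at a CM point. The weight and the exponent of $q$ are then those of \eqref{fab}.

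Finally push forward to $C$, sum over the components $C_0$, and divide by the degree of the cover. By the definition of $\cR$, the symbol is a homomorphism to $\cU/\cR$ from the subgroup of $\Pic(C)$ generated by CM points. Applying it gives the proposition.
\end{proof}

\subsection{Finite generation}

\begin{lemma}\label{sturm}
As a functional on $\cS$, every Fourier coefficient of every component is an $R$-linear combination of the Fourier coefficients of exponent at most $1/6$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a maximal ideal of $R$, and let $h\in\cS$ have all its coefficients of exponent at most $1/6$ in $\mathfrak p$. Suppose that $h\not\equiv0\pmod{\mathfrak p}$. After a finite extension of $R$, we can choose a linear combination $h'$ of the components such that $h'|\gamma$ is nonzero modulo a prime above $\mathfrak p$ for each of the $n$ elements $\gamma\in\SL_2(\Z/N')$. The product of these forms has level one and weight $2n$. Its reduction is nonzero and vanishes to order greater than $2n/12$, which is impossible.

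Hence $h\equiv0\pmod{\mathfrak p}$. Since $R$ is a Dedekind ring, this means $h\in\mathfrak p\cS$. So the map from $\cS$ to the free module of coefficients of exponent at most $1/6$ is injective, and it stays injective modulo every maximal ideal. It is therefore split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
Consider a symbol with form $Q=[m,r,n]$, where the basis is chosen so that $m$ is the minimum of $Q$. Choose $d$ with $Nd>4\sqrt{mn}$. By Fourier inversion in $b$, the symbol is an $R$-linear combination of the coefficients of $q^{n/N}$ in the series $f_{\mu,0,b}$.

By Proposition \ref{theta} and Lemma \ref{sturm}, it is then an $R$-linear combination of symbols with forms $Q'=[m,r',n']$ such that $n'+r'a+ma^2\le N/6$ for some $a$. Applying a $\Z[1/N]$-linear retraction $R\to\Z[1/N]$, we may take the coefficients in $\Z[1/N]$.

These forms satisfy $4mn'-r'^2\le2mN/3$, so their minima are at most $\sqrt{2mN/9}$. If $m\ge N$, the minima are smaller than $m$. If $m<N$, the discriminants are smaller than $N^2$ in absolute value. By induction on $m$, the module is generated by the symbols whose discriminant is smaller than $N^2$ in absolute value. There are finitely many of them.
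\end{proof}

\begin{corollary}\label{uniform}
There is an integer $C\ge1$ such that $Cw\in\cU_p$ for every prime $p$ and every $w\in\cM$ of finite order modulo $\cR$.
\end{corollary}

\begin{proof}
By Theorem \ref{fg} there is an integer $C'$ such that every such $w$ has $N^iC'w\in\cR$ for some $i$. By Proposition \ref{reciprocity} and Lemma \ref{bounded}(2), we get $C'w\in\cU_p$ for $p\nmid N$. For each of the primes $p\mid N$, the same two results give a power of $p$ that works for all $w$.
\end{proof}

\subsection{The Maass relations}

Fix a homomorphism $\lambda:\cU/\cR\to\C$, and write $c(\Lambda,Q,\nu,\mu)=\lambda(\xi(\Lambda,Q,\nu,\mu))$. For $\mathbf z$ in the Siegel space of genus two put
\[
\Phi_{\nu,\mu}(\mathbf z)=\sum_{Q>0}c(\Z^2,Q,\nu,\mu)\,\e(\tr(Q\mathbf z)/N),\qquad\mu\in M_2(\Z/N)^2 .
\]
Let $\rho$ be the direct sum over $\nu$ of the Weil representations of $\Sp_4(\Z/N)$ attached to the forms $\nu\det/N$. Conjugation by $\diag(1,1,s,s)$ multiplies $\nu$ by $s$. So $\rho$ extends to a unitary representation of $\GSp_4(\Z/N)$, in which
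\[
\bigl(\rho(\diag(U,s\,{}^tU^{-1}))^{-1}v\bigr)_{\nu,\mu}=v_{s\nu,\mu U^{-1}} .
\]

\begin{proposition}\label{siegel}
The series $\Phi=(\Phi_{\nu,\mu})$ is a Siegel cusp form of weight two and type $\rho$.
\end{proposition}

\begin{proof}
We use the theorem of Bruinier and Westerholt-Raum \cite{BR}: if $\rho$ has finite image, a formal series of Jacobi forms of type $\rho$ whose coefficients have the $\GL_2(\Z)$-symmetry of a Siegel modular form is the expansion of a Siegel modular form. The symmetry holds by the definition of $\xi$, and the translation law holds because $\deg\varphi\equiv\nu\det\mu(\varphi)$. It remains to show that, for fixed $m,\nu,\mu_1$, the series
\[
\Psi_\mu(\tau,z)=\sum_{r^2<4mn}c\bigl(\Z^2,[m,r,n],\nu,(\mu_1,\mu)\bigr)\,q^{n/N}\e(rz/N)
\]
converge and transform under $\SL_2(\Z)$ as a Jacobi form of weight two, index $m/N$ and type $\rho_1$.

By the symmetry, the coefficient depends only on $4mn-r^2$ and on $r$ modulo $2mN$. Hence $\Psi_\mu=\sum_{i\bmod2mN}h_i(\tau)\vartheta_i(\tau,z)$, where the $h_i$ are formal series and $\vartheta_i=\sum_{r\equiv i}q^{r^2/4mN}\e(rz/N)$. For each $\tau_0$ the functions $\vartheta_i(\tau_0,\cdot)$ are linearly independent. So there are $b_j\in\Z[1/2]$ with $\det(\vartheta_i(\tau_0,b_j))\ne0$. The series $\Psi_\mu(\tau,b_j)=\lambda(f_{\mu,0,b_j})$ converge by Proposition \ref{theta}. By Cramer's rule, $h_i$ is the expansion of a meromorphic function on $\fH$ with no pole at $\tau_0$. Since $\tau_0$ is arbitrary, $h_i$ converges.

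Now $\lambda(f_{\mu,a,b})=\e(ma(a\tau+b)/N)\,\Psi_\mu(\tau,a\tau+b)$. So \eqref{law} is the Jacobi transformation law along the sections $z=a\tau+b$ with $a,b\in\Z[1/2]$, and these are dense. Finally, $\Phi$ is cuspidal because no component has a singular Fourier coefficient.
\end{proof}

Let $\ell\equiv-1\pmod N$ be prime. The Hecke operators act on forms of type $\rho$ by
\[
\Phi\longmapsto\sum_\gamma s(\gamma)\,\rho(\gamma)^{-1}\det(C_\gamma\mathbf z+D_\gamma)^{-2}\,\Phi(\gamma\mathbf z),
\]
where $\gamma$ runs over the left cosets in a double coset and $s(\gamma)$ is its similitude. Let $T(\ell)$ and $T_1(\ell^2)$ correspond to $\diag(1,1,\ell,\ell)$ and $\diag(1,\ell,\ell^2,\ell)$, and put
\[
\cT_1=T(\ell),\qquad \cT_2=\ell\,T_1(\ell^2)+\ell^{-1}-\ell .
\]
We may choose block triangular representatives whose upper right block is divisible by $N$. The coefficients are unchanged by $\mu\mapsto-\mu$, so the scalar matrix $\ell$ acts by $\ell^{-2}$. The classical formulas \cite{And} therefore apply. Omitting $\mu$, they read
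\begin{align}
(\cT_1c)(\Lambda,Q,\nu)&=c(\Lambda,\ell Q,\ell\nu)+\sum_{\Lambda''}c(\Lambda'',\ell Q,\ell\nu)+\ell\,c(\ell^{-1}\Lambda,\ell Q,\ell\nu),\label{T1}\\
(\cT_2c)(\Lambda,Q,\nu)&=\sum_{\Lambda'}c(\Lambda',Q,\nu)+(i(Q)-\ell-1)\,c(\Lambda,Q,\nu)+\ell\sum_{\Lambda''}c(\Lambda'',Q,\nu).\label{T2}
\end{align}
Here $Q$ is integral on $\Lambda$, the lattices $\Lambda'\subset\Lambda\subset\Lambda''$ run over those of index $\ell$, and $i(Q)$ is the number of isotropic lines in $\Lambda/\ell\Lambda$. The spinor polynomial is
\begin{equation}\label{spinor}
1-\cT_1x+(\cT_2+2\ell)x^2-\ell\,\cT_1x^3+\ell^2x^4 .
\end{equation}

\begin{lemma}\label{commutation}
Apply \eqref{T1} and \eqref{T2} to the cycles $Z$ in place of the numbers $c$. Then
\[
\cT_1Z=(T_\ell\times1+1\times T_\ell)Z,\qquad \cT_2Z=(T_\ell\times T_\ell)Z .
\]
\end{lemma}

\begin{proof}
Since $(E,-\alpha)\simeq(E,\alpha)$, the correspondence $T_\ell$ is its own transpose.

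Both sides of the first identity count the triples $(y,y',\varphi)$ of $Z(\Lambda,\ell Q,\ell\nu)$ with multiplicities. The image of $\varphi(\Lambda)$ in $\Hom(E[\ell],E'[\ell])$ is a space of singular maps. According as its dimension is $2$, $1$ or $0$, the multiplicity on the left is $1$, $2$ or $2\ell+2$. The multiplicity on the right is the number of lines in $E[\ell]$ killed by $\varphi(\Lambda)$, plus the number of lines in $E'[\ell]$ that contain all the images. This is again $1$, $2$ or $2\ell+2$.

Both sides of the second identity count triples with $\varphi:\Lambda\to\Hom(E,E')[1/\ell]$ of degree $Q$. Put $\cL=\Hom(T_\ell E,T_\ell E')$, where $T_\ell$ now denotes the Tate module, and regard $\Lambda$ as a subgroup of $\cL\otimes\Q_\ell$. The pairs of $\ell$-isogenies to $E$ and $E'$ correspond to the $(\ell+1)^2$ self-dual lattices that meet $\cL$ with index $\ell$. These in turn correspond to the isotropic lines of $\cL/\ell\cL$. The multiplicity on the right is the number of these lattices that contain $\Lambda$.

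If $[\Lambda:\Lambda\cap\cL]>\ell$, both multiplicities are $0$. If this index is $\ell$, both are $1$: for $x\in\Lambda\setminus\cL$, the lattice must be generated by $x$ and by the elements of $\cL$ that pair integrally with $x$. If $\Lambda\subset\cL$, the right side counts the isotropic lines orthogonal to the image $\bar\Lambda$ of $\Lambda$ in $\cL/\ell\cL$. There are three cases.
\begin{itemize}
\item If $\dim\bar\Lambda=2$, then $\bar\Lambda^\perp$ has as many isotropic lines as $\bar\Lambda$, namely $i(Q)$.
\item If $\dim\bar\Lambda=1$, the number is $2\ell+1$ or $\ell+1$ according as $\bar\Lambda$ is isotropic or not. In both cases it is $i(Q)+\ell$.
\item If $\bar\Lambda=0$, the number is $(\ell+1)^2=i(Q)+\ell(\ell+1)$.
\end{itemize}
These are the multiplicities given by \eqref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maass}]
Put $B=1\times T_\ell$. Lemma \ref{commutation} gives $B^2Z-B\cT_1Z+\cT_2Z=0$. By \eqref{hecke}, $B$ multiplies every symbol by $\ell+1$. Hence
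\[
\bigl((\ell+1)^2-(\ell+1)\cT_1+\cT_2\bigr)\Phi=0 .
\]
This says that the value of \eqref{spinor} at $x=1$ kills $\Phi$. As $\Phi$ is cuspidal, it is a sum of eigenforms at $\ell$, and the spinor polynomial of each of them is divisible by $(1-x)(1-\ell x)$.

Consider a nonzero component of such an eigenform as a cusp form on the adelic group. Under $\GSp_4(\Q_\ell)$ it generates a unitary, and hence irreducible, spherical representation. Its Satake parameters are those of a representation $I$ induced from an unramified character of the Siegel parabolic subgroup. So it is a subquotient of $I$.

The form $Q$ defines a character of the unipotent radical of that subgroup. As $Q$ is nondegenerate, only the open Bruhat cell contributes to the corresponding twisted Jacquet module of $I$. This module is therefore one dimensional, and $\SO(Q)(\Q_\ell)$ acts on it through a character of the determinant, that is, trivially (compare \cite{PS}). By exactness, the action is trivial for every subquotient of $I$.

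So the $Q$-th Fourier coefficient of the adelic form takes the same value at $\diag(t,{}^tt^{-1})$ as at $1$. By strong approximation for $\SL_2$, these values are the same nonzero multiple of the classical coefficients at $t\Lambda$ and at $\Lambda$. Summing over the eigenforms gives $c(t\Lambda,Q,\nu,\mu)=c(\Lambda,Q,\nu,\mu)$. Since $\lambda$ was arbitrary, the theorem follows.
\end{proof}

\section{The finiteness of the Selmer group}\label{selmer}

From now on $C$ denotes a positive integer that depends only on $A$ and on the choices of $N$, $\pi$ and those made in Section \ref{cm}. It may be replaced by a multiple from line to line. In particular it never depends on $p$.

For a Galois number field $L$ and $P\in A(L)$, let $(L,P)$ denote the set $\Gal(L/\Q)$ marked by $\gamma\mapsto\gamma P$. We identify $w\in L^\times$ with $\sum_\gamma[\gamma]\otimes\gamma w$. Let $L\subset L'$, let $\theta\in\Z[\Gal(L'/\Q)]$, and suppose that $P=\Tr_{L'/L}\theta P'$. Then $[\gamma]\mapsto\sum_{\gamma'\mapsto\gamma}[\gamma']\theta$ is a map as in Lemma \ref{pullback} from $(L,P)$ to $(L',P')$. It sends
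\begin{equation}\label{star}
w\longmapsto\theta^*w,
\end{equation}
where $*$ inverts group elements.

\subsection{Heegner points and elliptic units}\label{cm}

Fix an imaginary quadratic field $K\subset\C$ in which all primes dividing $N$ split. For $c$ prime to $N$ let $\cO_c$ be the order of conductor $c$. Fix a basis $\alpha$ of $N^{-1}\cO_K/\cO_K=N^{-1}\cO_c/\cO_c$ with $\alpha(1,0)=1/N$. Put
\[
y_c=(\C/\cO_c,\alpha),\qquad H_c=K(y_c),\qquad P_c=\pi(y_c),\qquad u_c=g(y_c)\in\cO_{H_c}^\times .
\]
For a finite idele $s$ of $K$ put $sy_c=(\C/s\cO_c,s\alpha)$. By the theory of complex multiplication, this describes the action of $\Gal(H_c/K)$. That group is the quotient of the ideles by $K^\times$ and by the elements of $\widehat\cO_c^\times$ congruent to $1$ modulo $N$. The field $H_c$ is Galois over $\Q$.

\begin{lemma}\label{cmmaass}
Let $\ell\equiv-1\pmod N$ be prime, let $t\in(K\otimes\Q_\ell)^\times$ have norm one, and let $s$ be an idele. Then $(tsu_c/su_c)^C$ has an admissible $\Z_p$-lift for $(H_c,P_c)$, with $C$ independent of $c,\ell,t,s$ and $p$.
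\end{lemma}

\begin{proof}
The homomorphisms from $y_c$ to $sy_c$ form the lattice $\Lambda=s\cO_c$. Let $Q$, $\nu$, $\mu$ be its invariants. Let $Z^*$ be the part of the cycle $Z$ in which $\varphi$ is an isomorphism onto $\Hom(E,E')$. We claim that
\begin{equation}\label{orbit}
Z^*(\Lambda,Q,\nu,\mu)=\sum_{\gamma\in\Gal(H_c/\Q)}\gamma(y_c,sy_c).
\end{equation}

The triples on the left have two possible orientations, given by the action of ratios of elements of $\Lambda$ on the tangent space, and $\iota$ exchanges them. Take a triple with the orientation of $(y_c,sy_c)$. As $Q$ is primitive, $E$ and $E'$ have the same endomorphism ring, and it is $\cO_c$. So $E=\C/z\cO_c$ and $E'=\C/zs\cO_c$ for an idele $z$, with $\Lambda$ acting by multiplication.

The two level structures differ from $z\alpha$ and $zs\alpha$ by two matrices. Since $\mu$ is prescribed, these matrices are equal and commute with $\cO_K/N$. So they lie in $(\cO_K/N)^\times$ and can be absorbed into $z$. Thus the triple is a conjugate over $K$ of the given one, and it is determined by $zy_c$. This proves \eqref{orbit}.

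The cycle $Z(\Lambda)$ is the sum of the $Z^*(\Lambda'')$ over the integral lattices $\Lambda''\supset\Lambda$, whose indices divide $c$. Multiplication by $t$ matches these lattices with those for $t\Lambda$, and replacing $s$ by $ts$ does not change $Q,\nu,\mu$. By induction on the discriminant and Theorem \ref{maass}, the element $[Z^*(t\Lambda)]-[Z^*(\Lambda)]$ lies in $\cM$ and has finite order modulo $\cR$. By \eqref{orbit} it is the image of $tsu_c/su_c$ under $[\gamma]\mapsto\gamma y_c$. Now apply Corollary \ref{uniform} and Lemma \ref{pullback}.
\end{proof}

Let $q\equiv-1\pmod N$ be a prime that is inert in $K$, and let $c=q^n$ with $n\ge2$. Put
\[
H=H_c,\quad P=P_c,\quad u=u_c,\quad G=\Gal(H/K),\quad G_0=\Gal(H/H_{c/q}),\quad e=\sum_{\sigma\in G_0}(1-\sigma).
\]
The group $G_0$ has odd order $q$, and $\iota$ acts on it by inversion. Hence each of its elements is represented by an element of $(K\otimes\Q_q)^\times$ of norm one.

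\begin{lemma}\label{nonvanishing}
For suitable $q$ and $n$ the following hold.
\begin{enumerate}[(1)]
\item The point $eP$ has infinite order.
\item For every character $\chi$ of $G$ that is nontrivial on $G_0$, the $\chi$-component of $u$ spans the $\chi$-part of $\cO_H^\times\otimes\C$, which has dimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix two primes that are inert in $K$ and do not divide $N$, and take $q$ different from them. Their residue degrees in $H$ divide $2\,\#(\Z/N)^\times$. Reduction at these primes bounds $A(H)_{\rm tors}$ independently of $q$ and $n$. If $eP$ is torsion, then so is $(\sigma-1)P$ for every $\sigma\in G_0$, because $(\sigma-1)e=q(\sigma-1)$. So $\pi$ maps the $q$ distinct points $\sigma y_c$ into $P+A(H)_{\rm tors}$. This is impossible for large $q$.

(2) The dimension is given by Dirichlet's unit theorem. By Kronecker's second limit formula \cite{Lan}, $\sum_{\gamma\in G}\chi(\gamma)\log|\gamma u|$ is a nonzero multiple of the derivative at $s=0$ of
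\[
\int 1_{1+N\widehat\cO_c}(z)\,\chi^{-1}(z)\,|z|^s\,d^\times z,
\]
the integral being over the finite ideles. The local factors at the primes dividing $N$ are positive constants. So is the factor at $q$: the nonunits of $\cO_c\otimes\Z_q$ form the set $q\cO_{c/q}\otimes\Z_q$, which is stable under $(\cO_{c/q}\otimes\Z_q)^\times$, and $\chi$ is nontrivial on this group.

Hence the integral is a nonzero multiple of $L(\chi^{-1},s)$, with the Euler factors at $N$ removed. It has a simple zero at $s=0$, provided that $\chi$ is nontrivial on the decomposition group of each $\mathfrak p\mid N$. As $\mathfrak p$ is split, a generator of a power of $\mathfrak p$ has infinite order in $(K\otimes\Q_q)^\times/\Q_q^\times$. So the decomposition group of $\mathfrak p$ meets $\Gal(\bigcup_nH_{q^n}/H_q)\simeq\Z_q$ in an open subgroup. For large $n$ its image in $G$ therefore contains $G_0$.
\end{proof}

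We fix such $q$ and $n$. Let $\varepsilon$ be the quadratic character of $K$.

\begin{lemma}\label{point}
There are $s\in G$ and a homomorphism $\psi:\cO_H^\times\to\Z$ with $\psi\circ\iota=-\psi$ such that, with $P_0=seP$, the point
\[
R_0=2\sum_{\gamma\in\Gal(H/\Q)}\varepsilon(\gamma)\,\psi(\gamma u)\,\gamma P_0
\]
has infinite order.
\end{lemma}

\begin{proof}
The sum equals $(1+\iota)\sum_{\gamma\in G}\psi(\gamma u)\gamma P_0$. It is bilinear in $\psi$ and in $s\in\Z[G]$, so we may use complex coefficients. Choose $\chi$ such that the $\chi$-component $P_\chi$ of $eP$ is nonzero, and let $s$ be the corresponding projector. Then $\chi$ is nontrivial on $G_0$, so it differs from its conjugate under $\iota$.

By Lemma \ref{nonvanishing}(2) there is a functional $\psi_1$ with $\psi_1(\gamma w)=\chi^{-1}(\gamma)\psi_1(w)$ and $\psi_1(u)\ne0$. For $\psi=\psi_1-\psi_1\circ\iota$ the sum is $\#G\cdot\psi_1(u)\,(P_\chi+\iota P_\chi)$. This is nonzero, as $P_\chi$ and $\iota P_\chi$ lie in different eigenspaces.
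\end{proof}

We replace $\psi$ by a multiple so that two further conditions hold. First, $R_0$ generates a Zariski dense subgroup of an abelian subvariety $A_0\ne0$ of $A_H$. Second, for every $M\ge1$ and every $\zeta\in\mu_M$ there is an element $\tau_1$ that fixes $H(A[M],\mu_{2NM})$ and satisfies
\begin{equation}\label{tau1}
\tau_1(w^{1/M})=\zeta^{\psi(w)}\,w^{1/M}\qquad(w\in\cO_H^\times).
\end{equation}
This is possible by Proposition \ref{images}(2), applied to a basis of the units modulo torsion and to the integer $2NM\cdot\#(\cO_H^\times)_{\rm tors}$.

Let $\cE$ be the module attached to $(H,P_0)$, and let $B=\Z_p[\Gal(H/\Q)]$ be its quotient. Put
\[
b_0=2\sum_\gamma\varepsilon(\gamma)\psi(\gamma u)[\gamma]\in B.
\]
Let $S$ consist of the primes that divide $Np$ or ramify in $H$.

\begin{proposition}\label{units}
For every $w\in\cO_H^\times$, the unit $w^C$ has an admissible lift to $H^1(\Q,\cE(1))$, and this lift is unramified outside $S$.
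\end{proposition}

\begin{proof}
By Lemma \ref{nonvanishing}(2), a fixed power of $(se)^*w$ lies in $e\,\Z[G]\,u$. It is therefore a product of powers of units $\sigma\gamma u/\gamma u$ with $\sigma\in G_0$ and $\gamma\in G$. Apply Lemma \ref{cmmaass} with $\ell=q$, then Lemma \ref{pullback} with \eqref{star}, and then Lemma \ref{bounded}(1).
\end{proof}

\subsection{Kolyvagin classes}

Fix $p$, and let $\tau_0$ be as in Proposition \ref{images}(3). Let $M$ be a power of $p$ that does not divide the constant of that proposition, and let $\zeta$ be a primitive $M$-th root of unity.

\begin{definition}\label{suitable}
An element $F\in G_\Q$ is \emph{suitable} if
\begin{enumerate}[(a)]
\item $F=\iota$ on $H(\mu_{2NM})$;
\item $F=\iota\tau_0$ on $A[M]$;
\item $F^2(w^{1/M})=\zeta^{2\psi(w)}w^{1/M}$ for all $w\in\cO_H^\times$.
\end{enumerate}
\end{definition}

The element $\iota\tau_0\tau_1$, with $\tau_1$ as in \eqref{tau1}, is suitable. Indeed $\tau_0$ acts trivially on every metabelian extension of $H$, and (c) then follows from $\psi\circ\iota=-\psi$.

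\begin{proposition}\label{kolyvagin}
Let $\ell\notin S$ be a prime, and suppose that a Frobenius element $F$ at a place $\lambda\mid\ell$ of $\Qb$ is suitable. Then there is a class $\tilde\kappa\in H^1(\Q,\cE(1)/M)$ such that
\begin{enumerate}[(1)]
\item $\tilde\kappa$ is admissible at $S$ and unramified outside $S\cup\{\ell\}$;
\item its residue $\partial_\lambda\tilde\kappa\in(\cE/M)^{F=1}$ maps to $Cb_0$ in $B/M$.
\end{enumerate}
The constant $C$ is the same for all $p$, $M$ and $\ell$.
\end{proposition}

\begin{proof}
The prime $\ell$ is inert in $K$, it splits completely in $H/K$, and $\ell\equiv-1\pmod{2NM}$. Put $H'=H_{c\ell}$, $P'=P_{c\ell}$ and $u'=u_{c\ell}$. The extension $H'/H$ is cyclic of degree $\ell+1$, totally ramified above $\ell$ and unramified elsewhere. The conjugates of $y_{c\ell}$ over $H$ are the points of $T_\ell y_c$. So \eqref{hecke} gives
\[
\Tr_{H'/H}P'=a_\ell P,\qquad N_{H'/H}\,u'=u^{\ell+1}.
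\]
The reduction of $y_c$ above $\ell$ is supersingular, so every $\ell$-isogeny reduces to the Frobenius isogeny. Hence $u'\equiv u^\ell$ modulo each prime above $\ell$.

\emph{The derived class.} Let $\sigma$ generate $\Gal(H'/H)$, and put $D=\sum_{i=0}^\ell i\sigma^i$. By Hilbert's Theorem 90 we have $u'/u=\sigma\beta/\beta$ for some $\beta\in H'$. Since $(\sigma-1)D=\ell+1-N_{H'/H}$, the element
\[
\kappa=Du'/\beta^{\ell+1}
\]
lies in $H^\times$. Its valuations away from $\ell$ are divisible by $\ell+1$.

At a prime above $\ell$, the valuation of $\kappa$ in $H$ is minus the valuation of $\beta$ in $H'$. Also $u^{\ell-1}\equiv\sigma\beta/\beta\equiv(\sigma\varpi/\varpi)^{\ord\beta}$, where $\varpi$ is a uniformizer of $H'$. Let $z$ be the residue of $\sigma\varpi/\varpi$ at $\lambda$; it is a primitive $(\ell+1)$-th root of unity. Since $\gamma\sigma\gamma^{-1}=\sigma^{\varepsilon(\gamma)}$, we obtain
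\[
(\gamma u)^{\ell-1}\equiv z^{-\varepsilon(\gamma)\ord_\lambda(\gamma\kappa)}\pmod\lambda\qquad(\gamma\in\Gal(H/\Q)).
\]
Raise this to the power $(\ell+1)/M$. By Definition \ref{suitable}(c), the left side becomes $\zeta^{2\psi(\gamma u)}$. So the residue $\sum_\gamma\ord_\lambda(\gamma\kappa)[\gamma]\in B/M$ of $\kappa$ is a unit multiple of $b_0$.

\emph{The lift.} The element $\sigma^2$ is represented by an element of $(K\otimes\Q_\ell)^\times$ of norm one. Both the sum of the even and the sum of the odd integers in $[0,\ell]$ are divisible by $(\ell+1)/2$, and so by $M$. Hence, for $\gamma\in\Gal(H'/K)$,
\[
\gamma\kappa\equiv\prod_{i=0}^{\ell}\Bigl(\frac{\sigma^i\gamma u'}{\sigma^{i\bmod2}\gamma u'}\Bigr)^{i}\pmod{H'^{\times M}} .
\]
By Lemmas \ref{cmmaass} and \ref{bounded}(1), the class of $\gamma\kappa^C$ modulo $M$ has an admissible lift for $(H',P')$ that is unramified outside $S\cup\{\ell\}$. Choose $\theta\in\Z[\Gal(H'/K)]$ lifting $se$, so that $\Tr_{H'/H}\theta P'=a_\ell P_0$. By \eqref{star} and Lemma \ref{pullback}, $\kappa^C$ has a lift for $(H,a_\ell P_0)$ that satisfies (1).

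There is a map from $\cE$ to the module attached to $(H,a_\ell P_0)$ which is $a_\ell$ on $T$ and the identity on $B$. Modulo $M$ we have $a_\ell=F-F^{-1}$ on $T$. By Definition \ref{suitable}(b), the choice of $M$ and Nakayama's lemma, this map is injective with cokernel killed by $C$. Applying $C$ times its inverse gives a lift of a fixed power of $\kappa$ to $\cE(1)/M$, and this lift satisfies (1). After scaling by a unit it satisfies (2).
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a class in $H^1_f(\Q,W_p)$. By Lemma \ref{local}(1), for $M$ large it comes from a class $x\in H^1(\Q,T^*/M)$ which is unramified outside $S$, trivial at infinity, and of the form $\chi_v\cup\eta$ with $\eta\in(T^*)^{G_v}$ at each $v\in S$. We show that $Cx=0$.

\emph{Step 1: lifting $x$.} Apply Theorem \ref{CT} to
\[
0\to B^*/M\to\cE^*/M\to T^*/M\to0,
\]
where $*$ denotes the $\Z_p$-dual. On the middle term take the condition $\chi_v\cup(\cE^*)^{G_v}$ at $v\in S$, the zero condition at infinity, and the unramified condition elsewhere. Invariant functionals on $T$ extend to $\cE$, so $x$ lies in the Selmer group of the quotient. The dual condition on $\cE(1)/M$ at $v\in S$ is admissibility.

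An element of the Selmer group of $B(1)/M$ is a class in $H^\times/H^{\times M}$ that is locally the image of a class satisfying the dual conditions. Its valuations in $\Z/M$ vanish outside $S$. Above $S$ they are killed by the residue degrees, as one sees by taking for $\eta$ the characteristic function of a $G_v$-orbit. So its $[H:\Q]h_H$-th power, where $h_H$ is the class number, is the class of a unit. By Proposition \ref{units}, the second cokernel in Theorem \ref{CT} is killed by $C$. Hence so is the first, and $Cx$ lifts to a class
\[
\tilde x\in\Sel(\cE^*/M).
\]
We fix a cocycle representing it, and from now on we write $x$ for the image of this cocycle.

\emph{Step 2: reciprocity.} Let $F$ be suitable. By Chebotarev's theorem there is a prime $\ell\notin S$ with a Frobenius element that agrees with $F$ on the fields of Definition \ref{suitable} and on the splitting fields of $\cE/M$ and $\tilde x$. Let $\tilde\kappa$ be the class given by Proposition \ref{kolyvagin}.

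The local pairings of $\tilde x$ with $\tilde\kappa$ sum to zero, and they vanish at all places other than $\ell$. At $\ell$ the class $\tilde x$ is unramified, so the pairing is $\pm\langle\tilde x(F),\partial_\lambda\tilde\kappa\rangle$. Thus for every suitable $F$ there is an element $b_F\in\cE/M$ such that
\begin{equation}\label{orth}
Fb_F=b_F,\qquad b_F\longmapsto Cb_0\in B/M,\qquad\langle\tilde x(F),b_F\rangle=0 .
\end{equation}

\emph{Step 3: commutators.} Let $\cN=\Gal(\Qb/H(A[M],\mu_M))$. Let $\tau,\tau'\in\cN$, and put $\omega=\tau\tau'\tau^{-1}\tau'^{-1}$. The group $\cN$ acts through an abelian quotient on $\cE/M$, on the roots of unity, and on the $M$-th roots of the units of $H$. So $\omega$ acts trivially on all of these, and $\omega F$ is suitable whenever $F$ is.

The difference $b_F-b_{\omega F}$ lies in $A[M]^{F=1}$, which is killed by $C$ by the choice of $\tau_0$. As $\tilde x(\omega F)=\tilde x(\omega)+\tilde x(F)$, relation \eqref{orth} gives $C\langle\tilde x(\omega),b_F\rangle=0$. Now
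\[
\tilde x(\omega)=(\tau-1)\tilde x(\tau')-(\tau'-1)\tilde x(\tau),\qquad(\tau-1)b_F=C\delta(\tau),
\]
where $\delta:\cN\to A[M]$ is the Kummer homomorphism of $R_0$. Therefore
\begin{equation}\label{wedge}
C\bigl(\langle x(\tau),\delta(\tau')\rangle-\langle x(\tau'),\delta(\tau)\rangle\bigr)=0\qquad(\tau,\tau'\in\cN).
\end{equation}

\emph{Step 4: conclusion.} By Proposition \ref{images}(1), some $h\in G_H$ acts on $T$ as the scalar $t=2^{n_0}$, or as $t=3^{n_0}$ if $p=2$. Replacing $\tau$ by $h\tau h^{-1}$ multiplies the first term of \eqref{wedge} by $t^{-1}$ and the second by $t$. Hence $C(t^2-1)$ kills each term separately. We absorb the two possible values of $t^2-1$ into $C$.

By Proposition \ref{images}(2), $\delta(\cN)$ contains $C\cdot A_0[M]$. So $Cx(\cN)$ annihilates $A_0[M]$. The group $x(\cN)$ is stable under $G_\Q$, so the same holds for each conjugate of $A_0$. These conjugates generate $A$, because $A$ is simple over $\Q$. So their $M$-torsion subgroups generate a subgroup of $A[M]$ that contains $C\cdot A[M]$. It follows that $Cx$ vanishes on $\cN$.

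Thus $Cx$ is inflated from $\Gal(H(A[M],\mu_M)/\Q)$. The image of $h$ is central in this group and acts on $T^*/M$ as $t^{-1}$. So the cohomology of this group is killed by $t-1$. We conclude that $H^1_f(\Q,W_p)$ is killed by an integer that does not depend on $p$.
\end{proof}

\section{Appendix}\label{appendix}

We prove the reciprocity law stated in Section \ref{background}. The lift is the \'etale realization of a Steinberg symbol, and the work lies in checking admissibility at the primes where the reduction of $A$ has a toric part.

\begin{proof}[Proof of Proposition \ref{reciprocity}]
Let $f$ be a function on an isogeny curve $C$, with divisor supported at CM points. Let $\mathrm{pr}:C\to Y$ be the first projection, and let $g'$ be the pullback of $g$ by the second. Choose a finite Galois stable set $\Sigma\subset Y^{\rm cm}$ that contains the image of the support of $\dv f$, and put $U=Y\setminus\Sigma$.

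\emph{The lift.} The class $\mathrm{pr}_*(f\cup g')\in H^2(U,\Z_p(2))$ gives a class $z\in H^1(\Q,H^1(U_\Qb,\Z_p(2)))$, since $U$ is an affine curve. The module $H^1(U_\Qb,\Z_p(1))$ is the Tate module of the $1$-motive
\[
\bigl[\mathrm{Div}^0_{\Sigma\cup{\rm cusps}}\to\Pic^0(X_\Qb)\bigr].
\]
As $\pi$ kills the cusps, it maps this module to $\cE_\Sigma$. Let $b\in H^1(\Q,\cE_\Sigma(1))$ be the image of $z$. The image of $b$ in $H^1(\Q,\Z_p[\Sigma](1))$ is given by the tame symbols at $\Sigma$, so it equals $\pm[\dv f]$. It remains to show that $b$ is admissible at each prime $v$.

\emph{Topological classes.} We may work over a finite extension $k$ of $\Q_v$ as in Section \ref{localcond}, and we may assume that $k$ contains $\mu_N$. Since $[\dv f]$ is a unit, the valuation of $\eta(b)$ depends only on $\eta|_T$. For the same reason, if $\eta$ is a $G_k$-invariant functional on $H^1(U_{\bar k},\Z_p(1))$, the valuation of $\eta(z)$ depends only on the restriction of $\eta$ to $H^1(Y_{\bar k},\Z_p(1))$.

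A character of the torus of $\mathbb G$ defines a valuation map $|\mathbb G^{\rm an}|\to\R$, which we normalize so that it sends $\Pi$ into $\Z$. It induces $t:|A^{\rm an}|\to\R/\Z$. The pullback of the covering $\R\to\R/\Z$ is a $\Z$-torsor on $A^{\rm an}$, trivialized where $t=0$. The classes of these torsors span $(V^*)^{G_k}=\Hom(\Pi,\Q_p)$. Fix one of them and pull it back to $X^{\rm an}$. It is trivialized at the cusps, so it has a class in $H^1_c(|Y^{\rm an}|,\Z)$. It suffices to find one preimage $\eta\in H^1_c(|U^{\rm an}|,\Z)$ of this class such that $\eta(z)$ has valuation zero. Here $\eta$ is regarded as an \'etale class by the comparison theorem of \cite{Berk}, and then as a functional by Poincar\'e duality.

By the theory of the Tate curve, the region $X_\infty=\{|j|>1\}$ is a disjoint union of open discs, each of which contains a cusp. On an open disc $\pi$ lifts to $\mathbb G^{\rm an}$, and its projection to the abelian quotient lands in one residue class. There $t\circ\pi$ is given by the absolute value of an invertible function, so it is constant. Hence $t\circ\pi=0$ on the closure of $X_\infty$.

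Let $\Theta$ be the finite set of points above the Gauss point of the $j$-line. We can extend the trivialization of the torsor from $X_\infty$ to the closed set $X_\infty\cup\Theta$. The complement of this set is the disjoint union of the preimages of the residue classes of the closed points of the affine $j$-line over the residue field. So the class of the torsor comes from $H^1_c(|\Omega|,\Z)$, where $\Omega$ is a finite union of these preimages. As $\Sigma$ is finite, it lifts to a class $\eta\in H^1_c(|\Omega\setminus\Sigma|,\Z)$.

\emph{The valuation.} Let $\chi\in H^1(k,\Z/p^n)$ be the unramified character that sends Frobenius to $1$, and let $k'/k$ be the extension that it cuts out. By the projection formula, the valuation of $\eta(z)$ modulo $p^n$ is, up to sign, the trace of
\begin{equation}\label{fourfold}
\mathrm{pr}^*\eta\cup\chi\cup g'\cup f\in H^4_c\bigl(\mathrm{pr}^{-1}(U)_k,\Z/p^n(2)\bigr).
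\end{equation}

The function $g'$ is a unit in the integral closure of $\cO_k[j\circ\mathrm{pr}]$ in $C_k$, because the two $j$-invariants on $C$ are integral over each other. After henselization at a closed point of the affine $j$-line, this ring becomes a finite product of henselian local rings with finite residue fields. In such a ring every unit is a norm from its tensor product with $\cO_{k'}$. Elements of the henselization define analytic functions on the preimage of the residue class. Therefore $g'$ is a norm from $k'$ on $\mathrm{pr}^{-1}(\Omega)$, and $\chi\cup g'=0$ there.

Since $\mathrm{pr}^*\eta$ has compact support in $\mathrm{pr}^{-1}(\Omega\setminus\Sigma)$, the class \eqref{fourfold} vanishes. This holds for every $n$, so $b$ is admissible at $v$.
\end{proof}

\begin{thebibliography}{BPPS}

\bibitem[And]{And} Andrianov, Anatoli N.: Quadratic forms and Hecke operators. Grundlehren Math. Wiss. 286, Springer, 1987.

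\bibitem[Aok]{Aok} Aoki, Hiroki: Estimating Siegel modular forms of genus 2 using Jacobi forms. J. Math. Kyoto Univ. 40 (2000), 581--588.

\bibitem[Bei]{Bei} Beilinson, Alexander A.: Higher regulators and values of $L$-functions. J. Soviet Math. 30 (1985), 2036--2070.

\bibitem[Berk]{Berk} Berkovich, Vladimir G.: \'Etale cohomology for non-Archimedean analytic spaces. Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem[Ber]{Ber} Bertrand, Daniel: Galois representations and transcendental numbers. New advances in transcendence theory (Durham, 1986), Cambridge Univ. Press, 1988, 37--55.

\bibitem[Blo]{Blo} Bloch, Spencer: Algebraic $K$-theory and classfield theory for arithmetic surfaces. Ann. of Math. 114 (1981), 229--265.

\bibitem[BK]{BK} Bloch, Spencer; Kato, Kazuya: $L$-functions and Tamagawa numbers of motives. The Grothendieck Festschrift I, Progr. Math. 86, Birkh\"auser, 1990, 333--400.

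\bibitem[BL]{BL} Bosch, Siegfried; L\"utkebohmert, Werner: Degenerating abelian varieties. Topology 30 (1991), 653--698.

\bibitem[BR]{BR} Bruinier, Jan Hendrik; Westerholt-Raum, Martin: Kudla's modularity conjecture and formal Fourier--Jacobi series. Forum Math. Pi 3 (2015), e7.

\bibitem[BPPS]{BPPS} Busuioc, Cecilia; Park, Jeehoon; Patashnick, Owen; Stevens, Glenn: Modular symbols with values in Beilinson--Kato distributions. arXiv preprint, 2023.

\bibitem[Fla]{Fla} Flach, Matthias: A generalisation of the Cassels--Tate pairing. J. Reine Angew. Math. 412 (1990), 113--127.

\bibitem[Gea]{Gea} Gealy, Matthew T.: On the Tamagawa number conjecture for motives attached to modular forms. PhD thesis, California Institute of Technology, 2006.

\bibitem[GKZ]{GKZ} Gross, Benedict; Kohnen, Winfried; Zagier, Don: Heegner points and derivatives of $L$-series II. Math. Ann. 278 (1987), 497--562.

\bibitem[Jan]{Jan} Jannsen, Uwe: On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology. Galois groups over $\Q$, MSRI Publ. 16, Springer, 1989, 315--360.

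\bibitem[Kat]{Kat} Kato, Kazuya: $p$-adic Hodge theory and values of zeta functions of modular forms. Ast\'erisque 295 (2004), 117--290.

\bibitem[Kin]{Kin} Kings, Guido: The Tamagawa number conjecture for CM elliptic curves. Invent. Math. 143 (2001), 571--627.

\bibitem[Kol]{Kol} Kolyvagin, Victor A.: Euler systems. The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990, 435--483.

\bibitem[KL]{KL} Kubert, Daniel S.; Lang, Serge: Modular units. Springer, 1981.

\bibitem[KM]{KM} Kudla, Stephen S.; Millson, John J.: Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. Publ. Math. IH\'ES 71 (1990), 121--172.

\bibitem[Lan]{Lan} Lang, Serge: Elliptic functions. Second edition, Springer, 1987.

\bibitem[MS]{MS} Morgan, Adam; Smith, Alexander: The Cassels--Tate pairing for finite Galois modules. arXiv:2103.08530.

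\bibitem[PS]{PS} Piatetski-Shapiro, Ilya I.: On the Saito--Kurokawa lifting. Invent. Math. 71 (1983), 309--338.

\bibitem[Rib1]{Rib1} Ribet, Kenneth A.: Galois representations attached to eigenforms with Nebentypus. Modular functions of one variable V, Lecture Notes in Math. 601, Springer, 1977, 17--51.

\bibitem[Rib2]{Rib2} Ribet, Kenneth A.: On $\ell$-adic representations attached to modular forms II. Glasgow Math. J. 27 (1985), 185--194.

\bibitem[Sha]{Sha} Sharifi, Romyar: A reciprocity map and the two-variable $p$-adic $L$-function. Ann. of Math. 173 (2011), 251--300.

\bibitem[Som]{Som} Somekawa, M.: On Milnor $K$-groups attached to semi-abelian varieties. $K$-Theory 4 (1990), 105--119.

\bibitem[Win]{Win} Wintenberger, Jean-Pierre: D\'emonstration d'une conjecture de Lang dans des cas particuliers. J. Reine Angew. Math. 553 (2002), 1--16.

\bibitem[Yos]{Yos} Yoshida, Hiroyuki: Siegel's modular forms and the arithmetic of quadratic forms. Invent. Math. 60 (1980), 193--248.

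\bibitem[Zha]{Zha} Zhang, Wei: Modularity of generating functions of special cycles on Shimura varieties. PhD thesis, Columbia University, 2009.

\end{thebibliography}
\end{document}
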